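\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb,enumerate}
\usepackage{geometry}

\newcommand{\FF}{\mathbb{F}}
\newcommand{\bm}{\mathbf m}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\La}{\Lambda}
\newcommand{\la}{\lambda}
\newcommand{\lb}{\langle}
\newcommand{\rb}{\rangle}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\IBr}{IBr}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\mh}{mh}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\PSU}{PSU}
\DeclareMathOperator{\Sz}{Sz}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
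\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{hyp}[thm]{Hypothesis}
\newtheorem{rem}[thm]{Remark}
\newtheorem{exmp}[thm]{Example}
\numberwithin{equation}{section}

\begin{document}

\title{The Eaton--Moret\'o conjecture for fusion systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
To a saturated fusion system $\cF$ on a finite $p$-group $S$ and a compatible family $\alpha$ of cohomology classes, Kessar, Linckelmann, Lynd and Semeraro attach alternating sums $\bm(\cF,\alpha,d)$ which play the role of the number of irreducible characters of defect $d$. We prove their height zero conjecture and their Eaton--Moret\'o conjecture, at every prime and for every $\cF$, exotic or not: if $S$ is non-abelian of order $p^n$ and $p^r$ is its least non-linear character degree, then $\bm(\cF,\alpha,n-h)$ is zero for $0<h<r$ and positive for $h=r$. It follows that the Eaton--Moret\'o conjecture holds for every block which satisfies Robinson's ordinary weight conjecture. In particular it is a consequence of Dade's projective conjecture, which was previously known to imply only one of its two inequalities.
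\end{abstract}

\maketitle

\section{Introduction}\label{s:intro}

Let $p$ be a prime, $k$ an algebraically closed field of characteristic $p$, and $\cF$ a saturated fusion system on a group $S$ of order $p^n$. Let $\alpha$ be an \emph{$\cF$-compatible family} in the sense of \cite[Section 4]{KLLS19}. Thus $\alpha$ consists of classes $\alpha_Q\in H^2(\Out_\cF(Q),k^\times)$, one for each $\cF$-centric subgroup $Q$; these are respected by $\cF$-isomorphisms, and for $Q<P$ the classes $\alpha_Q$ and $\alpha_P$ have the same pull-back to the stabiliser of $Q$ in $\Aut_\cF(P)$. For $G\le\Out_\cF(Q)$ write $z(G)$ for the number of simple projective modules of the twisted group algebra $k_{\alpha_Q}G$, and for a finite $G$-set $\Omega$ put
\[
z(\Omega,G)=\sum_{\omega\in\Omega/G}z(G_\omega).
\]
Let $\Irr^d(Q)$ be the set of $\mu\in\Irr(Q)$ with $|Q|/\mu(1)=p^d$. Following \cite[Section 2]{KLLS19}, set
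\begin{equation}\label{e:m}
\bm(\cF,\alpha,d)=\sum_{Q}\sum_{\sigma}(-1)^{|\sigma|}\,z\big(\Irr^d(Q),\Out_\cF(Q)_\sigma\big).
\end{equation}
Here $Q$ runs over the $\cF$-classes of $\cF$-centric subgroups, $\sigma$ runs over the conjugacy classes of chains $1=X_0<\dots<X_m$ of $p$-subgroups of $\Out_\cF(Q)$ with all $X_i\unlhd X_m$, and $|\sigma|=m$.

If $S$, $\cF$ and $\alpha$ are the defect group, the fusion system and the K\"ulshammer--Puig classes of a block $B$, then Robinson's ordinary weight conjecture \cite{R96,R04} asserts that $B$ has exactly $\bm(\cF,\alpha,n-h)$ irreducible characters of height $h$. Kessar, Linckelmann, Lynd and Semeraro proposed that the integers \eqref{e:m} behave like character counts even when there is no block. This is part of a wider programme of giving exotic fusion systems a character theory, to which the determinant formula of Lawrence and Semeraro \cite{LS25} also belongs. Write $p^{\mh(S)}$ for the least degree of a non-linear irreducible character of $S$, with $\mh(S)=\infty$ if $S$ is abelian. Our main theorem settles Conjectures 2.8 and 2.9 of \cite{KLLS19}, which are the height zero conjecture and the Eaton--Moret\'o conjecture for fusion systems.

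\begin{thm}\label{t:main}
Let $\cF$ be a saturated fusion system on a non-abelian group $S$ of order $p^n$, let $\alpha$ be an $\cF$-compatible family and put $r=\mh(S)$. Then
\[
\bm(\cF,\alpha,n-h)=0\quad\text{for }0<h<r,\qquad\text{and}\qquad\bm(\cF,\alpha,n-r)>0 .
\]
\end{thm}

The vanishing statement is easy, and the substance of the theorem is the positivity. For a block $B$ with defect group $D$, let $\mh(B)$ be the least positive height of a character in $\Irr(B)$, or $\infty$ if there is none. Eaton and Moret\'o \cite{EM14} conjectured that $\mh(B)=\mh(D)$. This contains Brauer's height zero conjecture, whose proof was completed in \cite{MNST24}.

\begin{cor}\label{c:blocks}
If a block $B$ with defect group $D$ satisfies the ordinary weight conjecture, then $\mh(B)=\mh(D)$. In particular, if Dade's projective conjecture holds for all finite groups at the prime $p$, then so does the Eaton--Moret\'o conjecture.
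\end{cor}

Let us compare this with earlier work. Firstly, the inequality $\mh(B)\ge\mh(D)$ was deduced from Dade's projective conjecture in \cite{EM14}. The inequality $\mh(B)\le\mh(D)$ has been regarded as a separate problem, not covered by the counting conjectures; see \cite{MMR24,MS24}. Even the height zero conjecture had been derived from Dade's conjecture only with the help of a separate verification for the blocks of quasisimple groups \cite{NT13,KM17}. Secondly, the Eaton--Moret\'o conjecture has been studied for quasisimple and almost quasisimple groups in \cite{BM15,MS24}, and for principal blocks in \cite{MMR24,AGNS26}. Thirdly, it was proved for principal blocks of $p$-solvable groups by Navarro \cite{N24}, and recently for all blocks of $p$-solvable groups by Liu, Wang, Zhang and Zhou \cite{LWZZ26}. Since Robinson has proved the ordinary weight conjecture for $p$-solvable groups (see \cite{R00} and \cite[Section 2]{KLLS19}), Corollary \ref{c:blocks} contains these two results.

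We now describe the proof. Put $q=p^r$. Apart from $S$, only the centric radical subgroups $Q$ of index $q$ contribute to $\bm(\cF,\alpha,n-r)$. Join such a $Q$ to a character $\chi\in\Irr(S)$ if $\chi$ is induced from a linear character of $Q$. Then $\bm(\cF,\alpha,n-r)$ is a weighted Euler characteristic of the resulting bipartite graph (Proposition \ref{p:reduction}), and we must show that the vertices outweigh the edges. There are two ingredients.

\emph{(i) A descent (Section \ref{s:proof}).} For two such subgroups $Q,R$ let $f(Q,R)$ be the least order of a supplement to $Q'$ in $Q\cap R$. A Frattini argument shows that $f$ strictly decreases along paths in the graph, unless the action of $\Out_\cF(Q)$ on $\Irr(Q/Q')$ satisfies a very restrictive condition. For a Chevalley group over $\FF_p$ the subgroups $Q$ correspond to the nodes of the Dynkin diagram, and the descent is our substitute for the absence of cycles in that diagram.

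\emph{(ii) A local inequality (Sections \ref{s:modules}--\ref{s:local}).} The restrictive condition singles out a natural module for $\SL_2(q)$ or a $5$-dimensional module for $M_{11}$. We show that the term attached to $Q$ is then at least the total weight of the edges coming from this module and of certain degenerate edges.

Together these account for all edges except at most one at each $\chi$, and such an edge cancels against $\chi$. The outcome is an expression \eqref{e:positive} for $\bm(\cF,\alpha,n-r)$ as a sum of non-negative terms. A second use of the descent shows that some term is non-zero.

Besides standard facts on characters, blocks and fusion systems, and data from \cite{Atlas} on three small simple groups, we use the following four theorems.

\begin{thm}[Navarro--Tiep]\label{inp:nt}
Let $Z$ be a normal subgroup of a finite group $G$ and let $\nu\in\Irr(Z)$. If $\chi(1)/\nu(1)$ is prime to $p$ for all $\chi\in\Irr(G\mid\nu)$, then $G/Z$ has abelian Sylow $p$-subgroups.
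\end{thm}

\begin{proof}
See \cite[Thm. A]{NT13}.
\end{proof}

\begin{thm}[Kessar--Malle]\label{inp:km}
In a block with abelian defect groups, every irreducible character has height zero.
\end{thm}

\begin{proof}
See \cite{KM13}.
\end{proof}

\begin{thm}[Okuyama]\label{inp:awc}
Let $G$ be a $p$-solvable group, $X$ a Sylow $p$-subgroup, $Z$ a central $p'$-subgroup and $\nu\in\Irr(Z)$. Then $|\IBr(G\mid\nu)|\ge|\Irr(N_G(X)/X\mid\nu)|$.
\end{thm}

\begin{proof}
The blockwise Alperin weight conjecture holds for $G$; see \cite{IN95,B97}. Sum it over the blocks covering $\nu$ and retain only the weights belonging to $X$.
\end{proof}

\begin{thm}\label{inp:spe}
Let $G$ be a finite group of $p$-rank at least $2$ with a strongly $p$-embedded subgroup. Then $O^{p'}(G/O_{p'}(G))$ is one of the following: $\PSL_2(p^a)$; $\PSU_3(p^a)$; $\Sz(2^a)$ with $p=2$; ${}^2G_2(3^a)$, $\PSL_3(4)$ or $M_{11}$ with $p=3$; $\Aut(\Sz(32))$, ${}^2F_4(2)'$, $McL$ or $Fi_{22}$ with $p=5$; $J_4$ with $p=11$; or $A_{2p}$ with $p\ge5$.
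\end{thm}

\begin{proof}
This is a consequence of the classification of finite simple groups; see \cite[Thm. 7.6.1]{GLS98}.
\end{proof}

These are applied only to groups built from the automisers $\Out_\cF(Q)$, so no group realising $\cF$ is needed.

\medskip\noindent\textbf{Structure of the paper:} Section \ref{s:reduction} reduces \eqref{e:m} to a count on the graph above. Section \ref{s:modules} sets up the module theory, Section \ref{s:structure} determines the exceptional modules, and Section \ref{s:local} proves the local inequality. Theorem \ref{t:main} and Corollary \ref{c:blocks} are proved in Section \ref{s:proof}. We end with two examples and some remarks.

\section{Subgroups of index $q$}\label{s:reduction}

Keep the hypotheses of Theorem \ref{t:main}. Put $q=p^r$ and $E=\Out_\cF(S)$, a $p'$-group. Let $\cX$ be the set of irreducible characters of $S$ of degree $q$, and let $\cQ$ be the set of $\cF$-centric subgroups $Q$ of index $q$ in $S$ with $O_p(\Out_\cF(Q))=1$. For $Q\in\cQ$ write $\La_Q=\Irr(Q/Q')$.

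\begin{lem}\label{l:index}
Let $Q\le S$.
\begin{enumerate}
\item[(a)] If $|S:Q|<q$ then $Q'=S'$.
\item[(b)] If $|S:Q|=q$ then $S'\le Q$, and every linear character of $Q$ which is non-trivial on $S'$ induces irreducibly to $S$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) If $\la$ is a linear character of $Q$ then all constituents of $\Ind_Q^S\la$ are linear, so $S'\le\ker\la$. Hence $S'\le Q'$.

(b) Choose $P>Q$ with $|P:Q|=p$. Then $S'=P'\le Q$ by (a). If $\la$ is non-trivial on $S'$ then $\Ind_Q^S\la$ has degree $q$ and a non-linear constituent, so it is irreducible.
\end{proof}

\begin{lem}\label{l:Q}
Let $Q\in\cQ$, $G=\Out_\cF(Q)$ and $T=\Out_S(Q)\cong S/Q$.
\begin{enumerate}
\item[(a)] $G$ acts faithfully on $\La_Q$, and every $1\ne t\in T$ has the same fixed subgroup $\La_0=\Irr(Q/S')$.
\item[(b)] $T$ is an elementary abelian Sylow $p$-subgroup of $G$, and distinct conjugates of $T$ meet trivially.
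\item[(c)] Every $\cF$-conjugate of $Q$ is $E$-conjugate to $Q$.
\end{enumerate}
\end{lem}

\begin{proof}
All members of $\cQ$ are normal in $S$, hence fully normalised. So $T$ is a Sylow $p$-subgroup of $G$, and (c) follows from \cite[Part I, Lem. 2.6(c)]{AKO11}. The kernel of the action on $\La_Q$ is a normal $p$-subgroup of $G$, so it is trivial; the rest of (a) is Lemma \ref{l:index}(b).

Choose $\la\in\La_Q$ whose image in $\La_Q/\La_0$ has order $p$ and is fixed by $T$. Then $t\mapsto\la^t\la^{-1}$ embeds $T$ in $\Omega_1(\La_0)$, so $T$ is elementary abelian. Let $1\ne X\le T$. By Thompson's $A\times B$ lemma, $C_G(X)\cap C_G(\La_0)$ is a $p$-group. It contains $T$ and is normal in $N_G(X)$, so $T\unlhd N_G(X)$. If $X=T\cap T^g\ne1$ then $T^g\le N_G(X)$, whence $T^g=T$.
\end{proof}

Let $\cE$ be the set of pairs $(Q,\chi)\in\cQ\times\cX$ with $Q'\le\ker\chi$. We call its elements \emph{edges}. By Lemma \ref{l:index}(b), taking the constituents of $\chi|_Q$ identifies the edges at $Q$ with the $T$-orbits on $\La_Q\setminus\La_0$, all of which are regular.

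\begin{lem}\label{l:edges}
In the notation of Lemma \ref{l:Q}, let $\cC$ be an $N_G(T)$-invariant subset of $\La_Q\setminus\La_0$, and let $\cE(\cC)$ be the set of $E$-conjugates of the corresponding edges. Then $z(\cC,N_G(T))=z(\cE(\cC),E)$.
\end{lem}

\begin{proof}
Let $A$ be the stabiliser of $Q$ in $\Aut_\cF(S)$. Restriction $A\to N_G(T)$ is surjective by the extension axiom, and its kernel is $\Aut_Q(S)$ since $Q$ is centric \cite[Prop. A.8]{BLO03}. So the orbits on the two sides correspond. If $\la\in\cC$ and $\chi=\Ind_Q^S\la$, then $A_\la/\Aut_Q(S)$ maps isomorphically onto both $N_G(T)_\la$ and $E_{(Q,\chi)}$. The classes $\alpha_Q$ and $\alpha_S$ agree on $A_\la$, and hence on its quotient by the normal $p$-subgroup $\Aut_Q(S)$.
\end{proof}

\begin{prop}\label{p:reduction}
We have $\bm(\cF,\alpha,n-h)=0$ for $0<h<r$, and
\begin{equation}\label{e:euler}
\bm(\cF,\alpha,n-r)=z(\cX,E)+\sum_{Q\in\cQ/E}z(\La_Q,\Out_\cF(Q))-z(\cE,E).
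\end{equation}
\end{prop}

\begin{proof}
Let $0<h\le r$ and $d=n-h$. The subgroup $S$ contributes $z(\Irr^d(S),E)$ to \eqref{e:m}, which is $0$ if $h<r$ and $z(\cX,E)$ if $h=r$. A subgroup of index greater than $p^h$ has no character of defect $d$. A subgroup $Q$ with $O_p(\Out_\cF(Q))\ne1$ contributes $0$, by the usual cancellation of chains \cite{KR89}. This applies to every proper centric $Q$ of index less than $q$, because $\Out_S(Q)\ne1$ acts trivially on $Q/Q'$ by Lemma \ref{l:index}(a).

There remain the terms with $h=r$ and $Q\in\cQ$, for which $\Irr^d(Q)=\La_Q$. In the notation of Lemma \ref{l:Q}, each chain of positive length lies in a unique Sylow $p$-subgroup of $G$, and its stabiliser normalises that subgroup. Adding or removing this Sylow subgroup as the top term therefore cancels all classes of chains other than $(1)$ and $(1<T)$. So $Q$ contributes $z(\La_Q,G)-z(\La_Q,N_G(T))$. For $\la\in\La_0$ we have $T\unlhd N_G(T)_\la$, so $z(N_G(T)_\la)=0$. Now apply Lemma \ref{l:edges}.
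\end{proof}

\section{The action on linear characters}\label{s:modules}

For $Q\in\cQ$, the class $\alpha_Q$ is realised by a central extension $H$ of $\Out_\cF(Q)$ by a $p'$-group $Z$, together with some $\nu\in\Irr(Z)$. By Lemma \ref{l:Q} we are then in the following situation, which we assume until the end of Section \ref{s:local}.

\begin{hyp}\label{h:local}
$H$ is a finite group with $O_p(H)=1$ acting on a finite abelian $p$-group $\La$. The kernel of the action is a central $p'$-subgroup $Z$, and $\nu\in\Irr(Z)$. A Sylow $p$-subgroup $T$ of $H$ is elementary abelian of order $q>1$, its distinct conjugates meet trivially, and $C_\La(t)=C_\La(T)$ for all $1\ne t\in T$.
\end{hyp}

We write $\La$ additively, put $[\la,g]=\la^g-\la$, and set
\[
N=N_H(T),\qquad L=O^{p'}(H),\qquad\La_0=C_\La(T),\qquad\La_*=C_\La(L).
\]
Thus $H=LN$. For $Z\le G\le H$, the number $z(G)$ now counts the characters of defect zero in $\Irr(G\mid\nu)$, and $z(\Omega,G)$ is defined as before. We put $\kappa(G)=|\Irr(G\mid\nu)|$, so that $z(G)=\kappa(G)>0$ if $G$ is a $p'$-group. The same notation is used for quotients of $G$ in which $Z$ embeds.

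\subsection{The group $L$}

\begin{lem}\label{l:L}
Suppose $q>p$. Then $L$ is generated by two Sylow $p$-subgroups, and one of the following holds.
\begin{enumerate}
\item[(a)] $L\cong\SL_2(q)$ or $\PSL_2(q)$, and every subgroup of $H$ containing $T$ lies in $N$ or contains $L$.
\item[(b)] $L$ is quasisimple with centre of order prime to $p$, and $L/Z(L)$ appears in the table below. There are exactly $s$ subgroups $L_i$ with $T<L_i<L$ and $L_i=O^{p'}(L_i)$. Each is isomorphic to $\SL_2(q)$ or $\PSL_2(q)$, and any two generate $L$. Every conjugate of an $L_i$ not containing $T$ has a Sylow $p$-subgroup which together with $T$ generates $L$.
\end{enumerate}
\[
\begin{array}{c|c|c|c|c}
L/Z(L)&q&\text{normaliser of }T&\text{other maximal overgroups of }T&s\\\hline
M_{11}&9&3^2{:}SD_{16}&M_{10}&2\\
\PSL_3(4)&9&3^2{:}Q_8&A_6&6\\
{}^2F_4(2)'&25&5^2{:}4A_4&\PSL_2(25)&4
\end{array}
\]
\end{lem}

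\begin{proof}
The subgroup $N$ is strongly $p$-embedded in $H$. As $T$ is not cyclic, $O_{p'}(H)$ is generated by the centralisers in it of the non-trivial elements of $T$. So it lies in $N$, and therefore centralises $T$ and $L$. The groups in Theorem \ref{inp:spe} whose Sylow $p$-subgroups are abelian and intersect trivially are $\PSL_2(q)$ and the three in the table. Hence $L$ is a perfect central $p'$-extension of one of these. Any two Sylow $p$-subgroups of $\SL_2(q)$ generate it, which gives (a).

In the other cases, the maximal subgroups of $L/Z(L)$ containing $T$ are its normaliser and $s$ subgroups of the type shown \cite{Atlas}. This gives (b) except for the last sentence. A conjugate of $L_i$ not containing $T$ has $q+1>s$ Sylow $p$-subgroups, and at most one of them lies in each $L_j$. Any of the others generates $L$ with $T$.
\end{proof}

\subsection{Counting characters of defect zero}

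\begin{lem}\label{l:basic}
Let $Z\le G\le H$.
\begin{enumerate}
\item[(a)] If $T\le G$, then a $G$-invariant coset of a $G$-submodule of $\La$ which meets $\La_0$ contains a $G$-fixed vector.
\item[(b)] Two points of a transitive $G$-set whose stabilisers both meet $T$ non-trivially are conjugate under $N\cap G$.
\item[(c)] Let $\Psi$ be a $G/Z$-set with a $G$-invariant partition, and let $\cC\subseteq\Psi$ be $(N\cap G)$-invariant. Suppose that each part $\Omega$ meeting $\cC$ satisfies $T\cap G_\Omega\ne1$ and $z(\Omega,G_\Omega)\ge z(\Omega\cap\cC,N\cap G_\Omega)$. Then $z(\Psi,G)\ge z(\cC,N\cap G)$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) Average a $T$-fixed vector of the coset over its $G$-orbit, whose length is prime to $p$.

(b) Let the points be $\omega$ and $\omega^g$. The intersections of $T$ and of $T^g$ with $G_{\omega^g}$ are non-trivial, so they are Sylow $p$-subgroups of $G_{\omega^g}$ by the trivial intersection property. Multiplying $g$ by an element of $G_{\omega^g}$ we may assume that they coincide, and then $g\in N$.

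(c) The two sides are sums over the $G$-orbits and the $(N\cap G)$-orbits of parts respectively. Apply (b).
\end{proof}

\begin{lem}\label{l:nonzero}
We have $z(\La,H)>0$.
\end{lem}

\begin{proof}
We may assume that no stabiliser $H_\la$ is a $p'$-group. Then each contains a Sylow $p$-subgroup of $H$. The group $\Irr(\La)\rtimes H$ has non-abelian Sylow $p$-subgroups, so by Theorem \ref{inp:nt} it has an irreducible character over $\nu$ of degree divisible by $p$. This degree is $|H:H_\la|\psi(1)$ for some $\la\in\La$ and $\psi\in\Irr(H_\la\mid\nu)$, so $p$ divides $\psi(1)$. A defect group of the block of $\psi$ is an intersection of two Sylow $p$-subgroups. It is not a Sylow subgroup by Theorem \ref{inp:km}, so it is trivial.
\end{proof}

Call $\la\in\La$ \emph{quadratic} if $[\la,T]\le\La_0$. The quadratic vectors form an $N$-submodule. If $[\la,x]\in\La_0$ for a single $1\ne x\in T$ then $\la$ is quadratic, because $x$ fixes every $[\la,t]$. In particular this holds for the elements of
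\[
\cD=\{\la\in\La\setminus\La_0:\ [\la,x]\in\La_*\text{ for some }1\ne x\in T\},
\]
which we call \emph{degenerate}. The set $\cD$ is an $N$-invariant union of cosets of $\La_*$.

\begin{lem}\label{l:degenerate}
Let $\Omega$ be a coset of $\La_*$ contained in $\cD$ and put $G=H_\Omega$. Then $T\cap G\ne1$, each $H_\la$ with $\la\in\Omega$ is a $p'$-group, and $z(\Omega,G)\ge z(\Omega,N\cap G)$.
\end{lem}

\begin{proof}
The group $X=T\cap G$ is non-trivial, so it is a Sylow $p$-subgroup of $G$ with normaliser $N\cap G$. It acts semiregularly on $\Omega$. The normal subgroup $L\cap G$ acts on $\Omega$ by translations; let $K$ be the kernel. Then $K$ is a normal $p'$-subgroup of $G$ and $L\cap G=KX$. Hence $G=(N\cap G)K$, and $G$ and $N\cap G$ have the same orbits on $\Omega$.

Let $\la\in\Omega$. As $H_\la\cap L=K$, the group $H_\la$ is a $p$-complement in the $p$-solvable group $G_1=H_\la X$, and $N_{G_1}(X)/X\cong N_\la$. The members of $\IBr(G_1\mid\nu)$ remain linearly independent on $H_\la$. So Theorem \ref{inp:awc} gives $\kappa(H_\la)\ge|\IBr(G_1\mid\nu)|\ge\kappa(N_\la)$.
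\end{proof}

\subsection{Commutator pairs}
A \emph{commutator pair} $a=(X_a,\Xi_a)$ consists of subgroups $1\ne X_a\le T$ and $\Xi_a\le\La_0$ of the same order such that
\[
\Delta_a=\{\la\in\La:\ [\la,X_a]\le\Xi_a\}
\]
is strictly larger than $\La_0$. All vectors in $\Delta_a$ are quadratic. For $\la\in\Delta_a\setminus\La_0$ the homomorphism $X_a\to\Xi_a$, $x\mapsto[\la,x]$, is injective, and for $1\ne x\in X_a$ the map $\la\mapsto[\la,x]$ embeds $\Delta_a/\La_0$ in $\Xi_a$. Hence $\Xi_a$ is elementary abelian and
\begin{equation}\label{e:pair}
\Xi_a=\{[\la,x]:x\in X_a\}\quad(\la\in\Delta_a\setminus\La_0),\qquad|\Delta_a:\La_0|\le|\Xi_a|.
\end{equation}
We call $a$ \emph{degenerate} if $\Xi_a\cap\La_*\ne0$; in that case $\Delta_a\setminus\La_0\subseteq\cD$. Let $W_a$ be the $L$-submodule generated by $\Xi_a$. For two commutator pairs $a,b$ we write
\[
a\to b\qquad\text{if}\qquad\Xi_a^{\,g}\cap\Delta_b\ne0\ \text{ for all }g\in H .
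\]
This is the condition under which the descent of Section \ref{s:proof} can fail.

\begin{lem}\label{l:arrow}
Suppose that $a\to b$.
\begin{enumerate}
\item[(a)] Let $M$ be an $L$-submodule of $\La$ such that $[\Xi_a^{\,g}\cap\Delta_b,T]\le M$ for all $g\in L$. Then $\Xi_a\cap(M+\La_*)\ne0$.
\item[(b)] If $a$ is non-degenerate, then $\Xi_a^{\,g}\cap\Delta_b\not\le\La_0$ for some $g\in L$. Moreover $\Xi_b\le W_a$ and $b$ is non-degenerate.
\end{enumerate}
\end{lem}

\begin{proof}
(a) By Lemma \ref{l:basic}(a), applied to $LZ$, it is enough to find $0\ne\xi\in\Xi_a$ such that $\xi+M$ is $L$-invariant. If $q=p$ then $\Xi_a^{\,g}\le\Delta_b$ for all $g$. So $T$, and hence $L$, acts trivially on $(W_a+M)/M$. If $q>p$, choose $g\in L$ with $\lb T,T^g\rb=L$ and $0\ne\xi\in\Xi_a$ with $\xi^g\in\Delta_b$. Then $\xi^g+M$ is invariant under $T$ and $T^g$, hence under $L$, and so equals $\xi+M$.

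(b) The first assertion is (a) with $M=0$. Take $\theta\in(\Xi_a^{\,g}\cap\Delta_b)\setminus\La_0$. Then $\Xi_b=[\theta,X_b]\le W_a$. Since $T^g$ fixes $\theta$, Lemma \ref{l:degenerate} gives $\theta\notin\cD$, so $b$ is non-degenerate.
\end{proof}

\section{The exceptional modules}\label{s:structure}

Here we determine the non-degenerate pairs $a$ with $a\to a$. The second half of the next proof is the well-known description of quadratic $\SL_2$-modules (see \cite{Sm89} and \cite[Chapter I]{T01}); we include the argument in order to cover all primes at once.

\begin{lem}\label{l:sl2}
Suppose that $q>p$ and $T\le L_1\le L$ with $L_1\cong\SL_2(q)$ or $\PSL_2(q)$. Let $\theta\notin\La_0$ be a quadratic vector of order $p$ which is fixed by a Sylow $p$-subgroup $T^-$ of $L_1$, and let $M$ be the $L_1$-submodule that it generates. Then $L_1\cong\SL_2(q)$ and $M/C_M(L_1)$ is the natural module. If $p$ is odd then $M=[M,L_1]\oplus C_M(L_1)$.
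\end{lem}

\begin{proof}
Let $D=N_{L_1}(T)\cap N_{L_1}(T^-)$ and let $w\in L_1$ interchange $T$ and $T^-$. Since $L_1=T^-DT\cup T^-Dw$, every $L_1$-conjugate of $\theta$ is quadratic. Thus $[M,T,T]=0$. Put $\overline M=M/C_M(L_1)$. As $L_1$ is perfect it has no non-zero fixed vector in $\overline M$, and averaging $\theta$ over its orbit shows that $\overline M=[\overline M,L_1]$. Hence $\overline M=A\oplus A^-$, where $A=[\overline M,T]$ and $A^-=[\overline M,T^-]$.

Regard $\overline M$ as a left $\SL_2(q)$-module, and let $u_t\in T$ and $v_t\in T^-$ ($t\in\FF_q$) be the upper and lower unitriangular matrices. The maps $\varphi_t=u_t-1\colon A^-\to A$ and $\psi_t=v_t-1\colon A\to A^-$ are additive in $t$. The element $w_t=u_tv_{-1/t}u_t$ carries $A$ to $A^-$, which forces $\psi_{1/t}=\varphi_t^{-1}$. Then $w_1$ acts as $\varphi_1$ on $A^-$ and as $-\varphi_1^{-1}$ on $A$, and the relation $v_{-t}=w_1^{-1}u_tw_1$ gives $\psi_t=\varphi_1^{-1}\varphi_t\varphi_1^{-1}$. So $\rho_t=\varphi_1^{-1}\varphi_t$ is additive in $t$, with $\rho_1=1$ and $\rho_{1/t}=\rho_t^{-1}$. Hua's identity yields $\rho_{sts}=\rho_s\rho_t\rho_s$. Thus $\rho$ preserves powers, and it is a ring homomorphism since $\FF_q^\times$ is cyclic. This makes $A^-$ an $\FF_q$-space and identifies $\overline M$ with $A^-\otimes_{\FF_q}\FF_q^2$. As $\overline M$ is generated by a vector of $C_{\overline M}(T^-)=A^-$, it is the natural module. For odd $p$ the central involution of $\SL_2(q)$ inverts $\overline M$, which gives the remaining assertions.
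\end{proof}

\begin{prop}\label{p:structure}
Let $a=(X,\Xi)$ be a non-degenerate commutator pair with $a\to a$. Put $\Delta=\Delta_a$, $W=W_a$, $U=W+\La_*$ and $V=U/\La_*$. Then $X=T$, the $L$-module $V$ is irreducible, $U\cap\La_0$ maps onto $C_V(T)$, and one of the following holds.
\begin{enumerate}
\item[(I)] $q=p$, the group $L$ induces $\SL_2(p)$ on $W\cong V\cong\FF_p^2$, and $\Delta=W+\La_0$.
\item[(II)] $q>p$, $L\cong\SL_2(q)$ and $V$ is the natural module.
\item[(III)] $q=9$, $L\cong M_{11}$ and $W\cong V$ has dimension $5$ over $\FF_3$. It is spanned by lines $\lb e_1\rb,\dots,\lb e_{11}\rb$ permuted naturally by $L$, where $C_W(T)=\Xi=\lb e_1,e_2\rb$ and $\{e_3,\dots,e_{11}\}$ is a $T$-orbit. Moreover $\Delta=(W\cap\Delta)+\La_0$, and $(W\cap\Delta)\setminus\Xi$ consists of the $72$ distinct vectors $e_i-e_j$ with $i\ne j$ and $i,j\ge3$.
\end{enumerate}
\end{prop}

\begin{proof}
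By Lemma \ref{l:arrow}(b) there are $g\in L$ and $\theta\in(\Xi^g\cap\Delta)\setminus\La_0$.

\smallskip\noindent\emph{The case $q=p$.} Here $W\le\Delta$, so $T$ acts on $W$ as a group of transvections with centre $\Xi$. As $L$ does not centralise $\Xi$, its image in $\GL(W)$ has more than one Sylow $p$-subgroup. If the centre of one of these lies in the axis of another, then they generate a $p$-group and so coincide. Hence two distinct ones generate $\SL_2(p)$ on the plane spanned by their centres, and every line of this plane is the centre of some Sylow subgroup. The axis of an arbitrary Sylow subgroup contains such a line, which must therefore be its own centre. So $W$ is this plane, and (I) follows from \eqref{e:pair}.

\smallskip\noindent\emph{The case of Lemma \ref{l:L}(a).} Since $\Xi=[\theta,X]$, the vector $\theta$ generates $W$, and Lemma \ref{l:sl2} gives (II). The image of $U\cap\La_0$ in $C_V(T)$ is non-zero and $(N\cap L)$-invariant, so it is all of $C_V(T)$. Choose an $\FF_q$-basis $e,e'$ of $V$ and identify $T$ with $\FF_q$ so that
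\begin{equation}\label{e:natural}
C_V(T)=\FF_qe,\qquad[ce',t]=ct\,e\quad(c,t\in\FF_q).
\end{equation}
Then $\Xi=[\theta,X]$ maps isomorphically onto $c_0Xe$ for some $c_0\ne0$. Given $d\in\FF_q^\times$, take $h\in L$ with $e^h=de'$. A non-zero vector of $\Xi^h\cap\Delta$ has image $c_0xde'$ with $0\ne x\in X$, and taking commutators with $X$ gives $xdX=X$. Hence $d^{-1}=(xd)^{-1}x\in X$. Thus $X=T$.

\smallskip\noindent\emph{The case of Lemma \ref{l:L}(b).} Now $q=p^2$ and $p$ is odd. If $|X|=p$ then $W\le\Delta$, so $|W:C_W(T)|\le p$ and $|W:C_W(L)|\le p^2$. As $L$ is perfect it acts non-trivially on $W/C_W(L)$, but $L/Z(L)$ is not a section of $\GL_2(p)$. So $X=T$.

For each $i$, choose $h\in L_i\setminus N$ and a non-zero vector in $\Xi^h\cap\Delta$. Either this vector lies in $\La_0$, in which case $L_i$ fixes it, or Lemma \ref{l:sl2} applies to it. So one of the following holds:
\begin{enumerate}
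\item[(A)] $C_\Xi(L_i)\ne0$;
\item[(B)] $L_i\cong\SL_2(q)$, and $\Xi=[M_i,T]$ for a natural $L_i$-submodule $M_i$ of $\La$.
\end{enumerate}
As $a$ is non-degenerate, $C_\Xi(L_i)\cap C_\Xi(L_j)=0$ for $i\ne j$.

Suppose that $L/Z(L)\cong\PSL_3(4)$. Since $\Xi$ has only four lines, some $L_i$, say $L_1$, satisfies (B). Whenever $L_i$ satisfies (B) we have $\Delta=M_i+\La_0$ by \eqref{e:pair}. Consider the automorphisms $\varphi$ of $T$ for which there are $\la,\mu\in\Delta\setminus\La_0$ with $[\la,t]=[\mu,\varphi(t)]$ for all $t$. Computing in $M_i$, we see that they form a cyclic group of order $8$ whose subgroup of order $4$ is $\Aut_{L_i}(T)$. So $\Aut_{L_i}(T)$ is the same for all $L_i$ satisfying (B). The three subgroups of order $4$ in $\Aut_L(T)\cong Q_8$ are permuted transitively by the normaliser of $T$ in $\PGL_3(4)$, so each of them arises from exactly two of the six $L_i$. Hence at least four of the $L_i$ satisfy (A). An element $y\in N\cap L_1$ of order $4$ acts irreducibly on $\Xi$. It inverts $T$, so it lies in every $L_iZ(L)$ and normalises every $C_\Xi(L_i)$. Therefore four of the $L_i$ centralise $\Xi$, a contradiction.

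The other two groups have trivial Schur multiplier. So $L$ is simple, each $L_i$ is isomorphic to $\PSL_2(q)$ and satisfies (A), $C_\Xi(L_i)=\lb e_i\rb$ is a line, and $\Xi=\lb e_1,e_2\rb$. Take $h\in L_2\setminus N$. Then $e_1^h\notin\La_0$, since $L_2$ does not fix $e_1$. By Lemma \ref{l:sl2}, applied to $L_2$,
\begin{equation}\label{e:nonquad}
e_1^h\text{ is not quadratic.}
\end{equation}
By Lemma \ref{l:L}(b), after multiplying $h$ on the left by an element of $L_1$ we may assume that $\lb T,T^h\rb=L$. Then $\Xi^h\cap\La_0=0$. Suppose that $\Xi^y\ne\Xi$ for some $y\in N\cap L$. As $a\to a$, the plane $\Xi^h$ contains non-zero vectors of both $\Delta$ and $\Delta^y$. Their commutators with $T$ are $\Xi$ and $\Xi^y$, so they are linearly independent. Hence all of $\Xi^h$ is quadratic, contrary to \eqref{e:nonquad}. Thus $\Xi$ is $(N\cap L)$-invariant.

Suppose that $L\cong{}^2F_4(2)'$. An element of order $3$ in $N\cap L_1$ fixes $e_1$, so it centralises $\Xi\cong\FF_5^2$. All its conjugates in $N\cap L$ therefore fix $e_1$, and they lie in $L_1$ by maximality. This is impossible, because $(N\cap L_1)/T$ is cyclic while $(N\cap L)/T\cong4A_4$ has four Sylow $3$-subgroups.

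So $L\cong M_{11}$. The line $C_\Xi(L_1)$ is invariant under $N_L(L_1)=L_1N_{N\cap L}(L_1)\cong M_{10}$. Its orbit thus consists of eleven lines $\lb e_i\rb$, of which $T$ fixes two and permutes nine regularly. Choose $e_3,\dots,e_{11}$ to form a $T$-orbit. By \eqref{e:nonquad} none of them lies in $\Delta$. For distinct $i,j\ge3$ the plane $\lb e_i,e_j\rb$ is conjugate to $\Xi$, so $e_i\equiv\pm e_j\pmod\Delta$. Hence $T$ normalises, and so centralises, the line spanned by $e_3$ in $\La/\Delta$; that is, $e_i-e_j\in\Delta$.

It follows that $t\mapsto[e_3,t]+\Xi$ is a homomorphism $T\to\Delta/\Xi$. Let $W_1/\Xi$ be its image. Then $W=\lb e_3\rb+W_1$ has dimension at most $5$. Since $11$ divides $|L|$ and $3$ has order $5$ modulo $11$, the module $W$ is irreducible of dimension $5$, and $W\cap\Delta=W_1$ has dimension $4$. Two Sylow $3$-subgroups generate $L$, so $\dim C_W(T)\le2$ and $C_W(T)=\Xi$. Now $\Delta=W_1+\La_0$ by \eqref{e:pair}. Finally, each non-zero coset of $\Xi$ in $W_1$ is a $T$-orbit containing some $[e_3,t]$. So each of the $72$ vectors of $W_1\setminus\Xi$ has the form $e_i-e_j$, and (III) holds.
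\end{proof}

\section{The local inequality}\label{s:local}

In the situation of Proposition \ref{p:structure}, put $U_0=U\cap\La_0$ and let $U_1$ be the group of quadratic vectors in $U$. Write $V_0$ and $V_1$ for their images in $V$. Then $V_0=C_V(T)$. In cases (I) and (II) we have $V_1=V$, while in case (III) $V_1$ is the image of $W\cap\Delta$. In all cases $|V_1:V_0|=|V_0|=q$ and
\begin{equation}\label{e:onto}
U_0=[U_1,x]+\La_*\qquad(1\ne x\in T).
\end{equation}

\begin{lem}\label{l:count}
In the situation of Proposition \ref{p:structure}, suppose that $U$ is $H$-invariant and let $TZ\le G\le H$. Then
\[
z(V,G)\ge z(V_1\setminus V_0,N\cap G)\qquad\text{and}\qquad z(U,G)\ge z(U_1\setminus U_0,N\cap G).
\]
\end{lem}

\begin{proof}
We begin with the first inequality, which is trivial if $G\le N$.

\smallskip\noindent\emph{Case (I).} The kernel $K$ of $G$ on $V$ is a $p'$-group containing $Z$; bars denote images in $G/K\le\GL_2(p)$. We have $N\cap K=C_K(T)$, and $\overline{N\cap G}$ is the normaliser of $\overline T$. The stabiliser in $\overline{N\cap G}$ of a vector $v\notin V_0$ is faithful on $V_0$, so it is a cyclic $p'$-group. Let $\Theta$ be the set of $T$-invariant characters in $\Irr(K\mid\nu)$. The Glauberman correspondence is an $(N\cap G)$-equivariant bijection $\Theta\to\Irr(C_K(T)\mid\nu)$. Clifford theory for cyclic quotients therefore gives
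\[
z(V\setminus V_0,N\cap G)=\sum_{\vartheta\in\Theta/(N\cap G)}n(\vartheta),\qquad
n(\vartheta)=\sum_{v\in(V\setminus V_0)/J_\vartheta}|(J_\vartheta)_v|,
\]
where $J_\vartheta$ is the normaliser of $\overline T$ in $\overline{G_\vartheta}$. On the other hand, $z(V,G)$ is the sum, over the $G$-orbits of pairs $(v,\vartheta)\in V\times\Irr(K\mid\nu)$, of the number of characters of defect zero of $G_{(v,\vartheta)}$ over $\vartheta$. By Lemma \ref{l:basic}(b) it suffices to show that the pairs with a given $\vartheta\in\Theta$ contribute at least $n(\vartheta)$.

If $\overline{G_\vartheta}=J_\vartheta$, then the pairs with $v\notin V_0$ contribute exactly $n(\vartheta)$. Otherwise $\SL_2(p)\le\overline{G_\vartheta}$ and $n(\vartheta)=|\overline{G_\vartheta}:\SL_2(p)|$. Every group between $\SL_2(p)$ and $\GL_2(p)$ has trivial Schur multiplier, so $\vartheta$ extends to $G_\vartheta$. The Steinberg character has $n(\vartheta)$ extensions to $\overline{G_\vartheta}$, so the pair $(0,\vartheta)$ contributes at least $n(\vartheta)$ by Gallagher's theorem.

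\smallskip\noindent\emph{Case (II).} We may assume that $L\le G$. As $N\cap L$ is regular on $V\setminus V_0$, the stabiliser in $N\cap G$ of one of these vectors is a complement to $L$ in $G$. So the right-hand side is $\kappa(G/L)$. The Steinberg character of $L$ extends to $G/Z$, as a constituent of the permutation character on the Sylow $p$-subgroups. Hence the zero vector contributes $z(G)\ge\kappa(G/L)$.

\smallskip\noindent\emph{Case (III).} Identify $V$ with $W=[U,L]$. Since $\Out(M_{11})=1$ we have $H=L\times C_H(L)$. The $3'$-group $C_H(L)$ normalises $C_W(L_1)=\lb e_1\rb$, so it acts on $W$ by scalars. The subgroup $M_9=3^2{:}Q_8$ of $N\cap L$ is sharply $2$-transitive on $\{3,\dots,11\}$. Let $\la=e_i-e_j\in V_1\setminus V_0$, and let $y\in M_9$ be the involution interchanging $i$ and $j$. The group $M_9$ permutes the two $T$-orbits $\pm\{e_3,\dots,e_{11}\}$, and $y$ is a square in $M_9$, so $y$ preserves them and $\la^y=-\la$. It follows that $M_9$ is regular on $V_1\setminus V_0$. By Lemma \ref{l:L}(b) we may assume that $O^{3'}(G)$ is $L$ or $L_1$.

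Suppose that $G=L\times D$. The stabiliser $\Gamma$ of $\lb\la\rb$ in $N\cap L$ has order $4$, and $\Gamma\times D=\lb y\rb\times(N\cap G)_\la$. So the right-hand side is $2\kappa(D)$. The zero vector contributes at least $\kappa(D)$ to the left-hand side, since $M_{11}$ has a character of degree $45$. The stabiliser of $e_1$ has index at most $2$ in $M_{10}\times D$, and $M_{10}$ has two characters of degree $9$. So $e_1$ also contributes at least $\kappa(D)$.

Suppose that $O^{3'}(G)=L_1\cong A_6$, and put $\overline G=G/L_1$. Let $\Sigma$ be the set of the two regular orbits of $N\cap L_1$ on $V_1\setminus V_0$. Since $G=L_1(N\cap G)$, the right-hand side is $z(\Sigma,\overline G)$, which is at most $2\kappa(\overline G)$. The vector $\la$ is fixed by the Sylow $3$-subgroup fixing $i$ and $j$. It is fixed by no other, by Lemma \ref{l:L}(b), because it lies in neither $\lb e_i\rb$ nor $\lb e_j\rb$. So $G_\la$ is a $3'$-group and $z(G_\la)\ge\kappa(G_\la L_1/L_1)$. Hence, if $\Sigma'$ is the set of $L_1$-orbits meeting $V_1\setminus V_0$, these orbits contribute at least $z(\Sigma',\overline G)$ to $z(V,G)$. If $|\Sigma'|=2$ then $\Sigma'\cong\Sigma$ and we are done. If $|\Sigma'|=1$ they contribute at least $\kappa(\overline G)$. So does the zero vector, as the Steinberg character of $A_6$ extends to $M_{10}\times C_H(L)\ge G$.

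\smallskip\noindent\emph{The second inequality.} There is an $H$-equivariant map $\tau\colon U\to\La_*$ with $\tau(u+c)=\tau(u)+c$ for $c\in\La_*$. In case (III) take the projection along $W$. In cases (I) and (II) every $u\in U$ is fixed by a Sylow $p$-subgroup, and we let $\tau(u)$ be the average of its $L$-orbit. Then $u\mapsto(u+\La_*,\tau(u))$ is an isomorphism of $H$-sets $U\to V\times\La_*$ which carries $U_1\setminus U_0$ to $(V_1\setminus V_0)\times\La_*$. Apply Lemma \ref{l:basic}(c) to the parts $V\times\{c\}$.
\end{proof}

We can now prove the local ingredient of Theorem \ref{t:main}.

\begin{prop}\label{p:local}
Let $\cA$ be an $N$-invariant set of non-degenerate commutator pairs such that $a\to b$ or $b\to a$ for all $a,b\in\cA$, including the case $a=b$. Then there is an $N$-invariant subset $\cC$ of $\La\setminus\La_0$ with the following properties.
\begin{enumerate}
\item[(a)] $\cD\subseteq\cC$, and $\Delta_a\setminus\La_0\subseteq\cC\setminus\cD$ for all $a\in\cA$.
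\item[(b)] $z(\La,H)\ge z(\cC,N)$.
\item[(c)] If $\cD=\emptyset$ and $c$ is a commutator pair with $c\to a$ for some $a\in\cA$, then $\Delta_c\setminus\La_0\subseteq\cC$.
\end{enumerate}
\end{prop}

\begin{proof}
If $\cA$ is empty, take $\cC=\cD$ and use Lemmas \ref{l:basic}(c) and \ref{l:degenerate}. Assume that it is not. Proposition \ref{p:structure} applies to each $a\in\cA$. By Lemma \ref{l:arrow}(b) and the irreducibility of $V$, the module $U=W_a+\La_*$ does not depend on $a$. It is therefore invariant under $H=LN$. Put
\[
\cC=\Big(\cD\ \cup\ (U_1+\La_0)\ \cup\ \bigcup_{a\in\cA}\Delta_a\Big)\setminus\La_0 .
\]
All vectors in $\cC$ are quadratic.

(a) This holds because $X_a=T$ and $\Xi_a\cap\La_*=0$.

(b) Call a coset $\Omega$ of $U$ \emph{special} if it meets $\cC\setminus\cD$. A special coset is $T$-invariant. We claim that it meets $\La_0$ or satisfies $H_\Omega\le N$.

Suppose that it does neither. Then $\Omega=\la+U$ with $\la\in\Delta_a$ for some $a\in\cA$, we are in case (II), and $L\le H_\Omega$. Use the coordinates \eqref{e:natural}. A complement $D\cong\FF_q^\times$ to $T$ in $N\cap L$ fixes some $\mu\in\Omega$, by coprime action. Write $\beta(t)e$ for the image of $[\mu,t]$ in $V_0$. An element $d\in D$ acts on $V_0$ by $d$ and on $T$ by $d^2$, so $\beta(d^2t)=d\beta(t)$. If $\beta=0$ then $t\mapsto[\mu,t]$ is a $D$-invariant homomorphism $T\to\La_*$. It is zero since $T=[T,D]$, so $\mu\in\La_0$, which is not the case. Hence $\beta\ne0$, which forces $p=2$ and $\beta(t)=\beta(1)\sqrt t$. For each $\gamma\in\FF_q^\times$ the equation $\beta(t)+\gamma t=0$ then has a non-zero solution, so $\mu+u\in\cD$ for all $u\in U\setminus U_0$. By Lemma \ref{l:arrow}(b) there is $\theta\in(U\cap\Delta_a)\setminus U_0$. The vectors $\la$ and $\la+\theta$ of $\Omega$ are distinct modulo $U_0$, and neither lies in $\cD$ by (a). This contradiction proves the claim.

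Next we show that $z(\Omega,H_\Omega)\ge z(\Omega\cap\cC,N_\Omega)$ for every special $\Omega$. This is trivial if $H_\Omega\le N$. Otherwise $\Omega$ contains an $H_\Omega$-fixed vector $\eta$, by the claim and Lemma \ref{l:basic}(a). Translation by $\eta$ identifies $U$ with $\Omega$ and $U_1\setminus U_0$ with $\Omega\cap\cC$, and Lemma \ref{l:count} applies.

Now partition $\La$ into the $H$-conjugates of the special cosets and the cosets of $\La_*$ which lie outside these. A conjugate of a special coset which meets $\cC$ is stabilised by a non-trivial element of $T$, so it is itself special by Lemma \ref{l:basic}(b). A part of the second kind which meets $\cC$ lies in $\cD$. So (b) follows from Lemmas \ref{l:basic}(c) and \ref{l:degenerate}.

(c) As $[\Delta_a,T]\le U$, Lemma \ref{l:arrow}(a) gives $\Xi_c\cap U_0\ne0$. Let $\la\in\Delta_c\setminus\La_0$. By \eqref{e:pair} we have $[\la,x]\in U_0$ for some $x\ne1$, and by \eqref{e:onto} there is $u\in U_1$ with $[\la-u,x]\in\La_*$. Since $\cD$ is empty, $\la-u\in\La_0$.
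\end{proof}

\section{Proof of Theorem \ref{t:main}}\label{s:proof}

We return to the notation of Section \ref{s:reduction}. For $Q\in\cQ$ let $H_Q$, $N_Q$ and $\cD_Q$ be the objects attached to $\La_Q$ and $\alpha_Q$ in Section \ref{s:modules}, with $T$ identified with $S/Q$.

Call distinct $Q,R\in\cQ$ \emph{adjacent} if $Q'R'\ne S'$. In that case put
\[
a(Q,R)=\big(QR/Q,\ \Irr(Q/Q\cap R)\big).
\]
This is a commutator pair for $\La_Q$. Indeed, its two members have the same order, $S'\le Q\cap R$, and $[Q\cap R,R]\le R'$ gives
\begin{equation}\label{e:delta}
\Irr(Q/S')<\Irr(Q/Q'R')\le\Delta_{a(Q,R)} .
\end{equation}
Define
\[
f(Q,R)=\min\{|P|:\ P\le Q,\ PQ'=Q\cap R\}.
\]

\begin{lem}[Descent]\label{l:descent}
Let $R_1,R_2\in\cQ$ be adjacent to $Q\in\cQ$, with $R_1=R_2$ allowed. Then $f(R_2,Q)<f(Q,R_1)$ or $a(Q,R_1)\to a(Q,R_2)$.
\end{lem}

\begin{proof}
Suppose that the second alternative fails. By \eqref{e:delta} there is $\varphi\in\Aut_\cF(Q)$ such that no non-trivial linear character of $Q$ is trivial on both $\varphi(Q\cap R_1)$ and $R_2'$. So $\varphi(Q\cap R_1)R_2'=Q$. Choose $P$ of order $f(Q,R_1)$ with $PQ'=\varphi(Q\cap R_1)$. Then $PR_2'Q'=Q$, and since $Q'\le\Phi(Q)$ we obtain $PR_2'=Q$. Dedekind's law gives $(P\cap R_2)R_2'=Q\cap R_2$. Also $P\not\le R_2$, because $Q\ne R_2$. Hence $f(R_2,Q)\le|P\cap R_2|<|P|$.
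\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
By Proposition \ref{p:reduction} it remains to show that \eqref{e:euler} is positive. For adjacent $Q,R$ put $f_0(Q,R)=0$ if $a(Q,R)$ is degenerate, and $f_0(Q,R)=f(Q,R)$ otherwise. Set
\[
\cA_Q=\{a(Q,R):\ R\text{ is adjacent to }Q\text{ and }0<f_0(Q,R)\le f_0(R,Q)\}.
\]
These definitions are invariant under $\Aut_\cF(S)$, so $\cA_Q$ is $N_Q$-invariant by the extension axiom. Suppose that $R_1,R_2$ satisfy the condition defining $\cA_Q$, with $f(Q,R_1)\le f(Q,R_2)$. Then $f(Q,R_1)\le f(R_2,Q)$, so $a(Q,R_1)\to a(Q,R_2)$ by Lemma \ref{l:descent}. Thus Proposition \ref{p:local} applies to $\cA_Q$ and provides a set $\cC_Q\subseteq\La_Q$. We choose $\cC_Q$ for one $Q$ in each $E$-orbit and transport it to the others.

Call an edge $(Q,\chi)$ \emph{covered} if the constituents of $\chi|_Q$ lie in $\cC_Q$, and \emph{free} otherwise.

\smallskip\noindent\emph{Non-negativity.} Let $(Q,\chi)$ and $(R,\chi)$ be distinct edges. Then $Q'R'\le\ker\chi$, so $Q$ and $R$ are adjacent, and the constituents of $\chi|_Q$ lie in $\Delta_{a(Q,R)}$ by \eqref{e:delta}. If $f_0(Q,R)\le f_0(R,Q)$, then $a(Q,R)$ is degenerate or lies in $\cA_Q$, and $(Q,\chi)$ is covered by Proposition \ref{p:local}(a). In other words,
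\begin{equation}\label{e:free}
\text{if $(Q,\chi)$ is free, then }f_0(Q,R)>f_0(R,Q).
\end{equation}
In particular each $\chi\in\cX$ lies on at most one free edge. Let $\cY$ be the set of $\chi\in\cX$ which lie on none. The free edges form an $E$-set isomorphic to $\cX\setminus\cY$, and the covered edges are counted by Lemma \ref{l:edges}. So \eqref{e:euler} becomes
\begin{equation}\label{e:positive}
\bm(\cF,\alpha,n-r)=z(\cY,E)+\sum_{Q\in\cQ/E}\big(z(\La_Q,H_Q)-z(\cC_Q,N_Q)\big).
\end{equation}
Every term is non-negative by Proposition \ref{p:local}(b).

\smallskip\noindent\emph{Positivity.} Suppose that every term of \eqref{e:positive} is zero. As $E$ is a $p'$-group, $\cY$ is empty. So every $\chi\in\cX$ lies on a free edge, and in particular $\cQ\ne\emptyset$. By Lemma \ref{l:nonzero} each $\cC_Q$ is non-empty. Hence there are triples $(Q,R,\chi)$ such that $(Q,\chi)$ is a free edge and $(R,\chi)$ is a covered edge. Choose one with $f(Q,R)$ minimal, and put $c=a(Q,R)$. By \eqref{e:free}, $c$ is non-degenerate.

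Pick $\mu\in\cC_Q$, with $\mu\in\cD_Q$ if $\cD_Q$ is non-empty, and put $\psi=\Ind_Q^S\mu$. Let $(R_1,\psi)$ be the free edge at $\psi$. Then $(R_1,Q,\psi)$ is another triple of the kind considered, so $f(R_1,Q)\ge f(Q,R)$. Put $b=a(Q,R_1)$. Lemma \ref{l:descent} gives $c\to b$, so $b$ is non-degenerate by Lemma \ref{l:arrow}(b). Applying \eqref{e:free} to $(R_1,\psi)$ now shows that $b\in\cA_Q$.

Since $\mu\in\Delta_b$, Proposition \ref{p:local}(a) gives $\mu\notin\cD_Q$. By the choice of $\mu$, the set $\cD_Q$ is empty. The constituents of $\chi|_Q$ lie in $\Delta_c$, so they lie in $\cC_Q$ by Proposition \ref{p:local}(c). This contradicts the freeness of $(Q,\chi)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:blocks}]
If $D$ is abelian, both sides are infinite by Theorem \ref{inp:km}. Otherwise apply Theorem \ref{t:main} to the fusion system of $B$ and its K\"ulshammer--Puig classes, which form a compatible family \cite[Section 1]{KLLS19}. The last assertion follows because Dade's projective conjecture for all finite groups implies the ordinary weight conjecture for all finite groups, by Eaton's theorem \cite{E04}; see also \cite[Section 2]{KLLS19}.
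\end{proof}

\section{Two examples}\label{s:example}

We evaluate \eqref{e:positive} in two cases with $\alpha=0$ and $r=1$. They show that either part of the formula can be the only source of positivity.

\begin{exmp}
Let $\cF$ be one of the three exotic systems of Ruiz and Viruel \cite{RV04} on $S=7^{1+2}_+$. Then $\cQ$ consists of all eight maximal subgroups, and each $\Out_\cF(Q)$ lies between $\SL_2(7)$ and $\GL_2(7)$. Any two members of $\cQ$ are adjacent, with $f_0(Q,R)=7$. So every edge is covered and $\cY=\cX$. Both $z(\La_Q,H_Q)$ and $z(\cC_Q,N_Q)$ equal $|\Out_\cF(Q):\SL_2(7)|$, so the sum over $Q$ vanishes. Hence $\bm(\cF,0,2)=z(\cX,E)$, which is the number of conjugacy classes of $C_E(Z(S))$.
\end{exmp}

\begin{exmp}
Let $\cF$ be the $p$-fusion system of $G_2(p)$ with $p\ge5$, so that $|S|=p^6$. Then $\cQ$ consists of the unipotent radicals $Q\cong p^{1+4}_+$ and $R$ of the two maximal parabolic subgroups containing $S$, each with outer automiser $\GL_2(p)$. Here $\La_R$ is a natural module and $\La_Q$ is the space of binary cubic forms. We have $f_0(R,Q)=p$ and $f_0(Q,R)=p^4$. So the edges at $R$ are covered, and the term of $R$ vanishes as in the previous example. Also $\cC_Q=\emptyset$, and every $\chi\in\cX$ lies on the free edge $(Q,\chi)$, so $\cY=\emptyset$.

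In $z(\La_Q,H_Q)$, the zero form and the form $x^2y$ each contribute $p-1$, and $x^3$ contributes $0$. The three orbits of forms with distinct roots have stabilisers $S_3$, $C_2$ and $C_3$. Thus
\[
\bm(\cF,0,5)=2(p-1)+3+2+3=2p+6,
\]
which is the number of irreducible characters of $G_2(p)$ whose degree has $p$-part $p$ \cite{CR74}.
\end{exmp}

\section{Concluding remarks}\label{s:remarks}

\begin{rem}
Theorem \ref{t:main} is unconditional, but it does not by itself prove the Eaton--Moret\'o conjecture for blocks, since the ordinary weight conjecture is open. Corollary \ref{c:blocks} needs that conjecture only for the block $B$ itself, and only at the heights $1,\dots,\mh(D)$.
\end{rem}

\begin{rem}
Conjecture 2.5 of \cite{KLLS19} asks for $\bm(\cF,\alpha,d)\ge0$ at every defect $d$. Theorem \ref{t:main} proves this for $d\ge n-\mh(S)$. When $\mh(S)=1$, our proof of non-negativity does not use the classification of finite simple groups, which enters the proof of strict positivity only through Lemma \ref{l:nonzero}. At smaller defects longer chains of subgroups contribute, and a higher-dimensional replacement for Lemma \ref{l:descent} would be needed.
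\end{rem}

\end{document}
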